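\documentclass[12pt]{article}
\title{Definable types and imaginaries in the field of transseries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Mm}{\mathbb{M}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\No}{\mathbf{No}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\code}[1]{\ulcorner #1 \urcorner}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
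\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\maketitle

\begin{abstract}
  We prove elimination of imaginaries for the differential field $\Tt$
  of transseries, by studying its definable types. First, every
  non-empty definable set contains a type that is definable over the
  code of the set. Second, every definable type is coded by a sequence
  of definable modules over the valuation ring. Third, every imaginary
  is interdefinable with the code of a single such module. It follows
  that every interpretable set has a definable linear order. Lastly,
  the geometric sorts, which suffice for algebraically closed, real
  closed, and $p$-adically closed valued fields, do not suffice for
  $\Tt$.
\end{abstract}

\section{Introduction}

This paper concerns two related topics in the model theory of the
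ordered differential field $\Tt$ of logarithmic-exponential
transseries: imaginaries and definable types.

\subsection{Imaginaries}
Aschenbrenner, van den Dries, and van der Hoeven \cite{ADH}
axiomatized $\Tt$ and proved quantifier elimination for it. Their
theorem describes the definable sets, but leaves open the problem of
describing quotients by definable equivalence relations. The convex
hull $\Oo$ of the constant field $\Rr$ is a definable valuation ring,
so one expects an answer resembling those known for valued fields.

Haskell, Hrushovski, and Macpherson \cite{HHM} eliminated imaginaries
in algebraically closed valued fields by adding the \emph{geometric
sorts}, which code lattices and elements of their reductions. The
same sorts suffice for real closed valued fields \cite{mellor} and
$p$-adically closed fields \cite{HMR}. They also suffice for
existentially closed valued fields with a contractive derivation
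\cite{rideau}, and for several valued fields with a generic derivation
\cite{CP}. We know of no earlier result of this kind for $\Tt$, where
the derivation defines new cuts and new valuations. Our main theorem
says that all the imaginaries of $\Tt$ nevertheless come from linear
algebra over $\Oo$.

\begin{theorem}[{= Theorem~\ref{uniform}}] \label{main0}
  Let $E$ be a definable equivalence relation on a definable set $X
  \subseteq \Tt^n$. Then there are an integer $N$ and a family
  $\{M_a\}_{a \in X}$ of $\Oo$-submodules of $\Tt^N$, definable over
  the same parameters as $E$, such that
  \[ a \mathrel{E} b \iff M_a = M_b. \]
\end{theorem}

In other words, $\Tt$ eliminates imaginaries once we add sorts for the
codes of definable $\Oo$-submodules. The same then holds in every
elementarily equivalent field, such as the surreal numbers with the
Berarducci--Mantova derivation \cite{BM,surreal}. Codes for definable
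submodules go back to \cite{HHM}. They are also used by Vicar\'ia
\cite{vicaria} and by Rideau-Kikuchi and Vicar\'ia \cite{RV} for
henselian fields whose value groups have many definable cuts. In real
closed valued fields such codes reduce to the geometric sorts. In
$\Tt$ they do not:

\begin{theorem}[{= Theorem~\ref{sharp}}] \label{sharp0}
  Let $I$ be the set of $f \in \Tt$ with $|f| < e^{x/n}$ for all $n
  \ge 1$. Then $I$ is a $0$-definable additive subgroup, and there is
  no definable injection from $\Tt/I$ into a finite product of
  geometric sorts.
\end{theorem}

We do not give a list of all the definable $\Oo$-submodules; see
Section~\ref{open}. Such a list is not needed for applications like
the following.

\begin{corollary}[{= Corollary~\ref{order}}]
  Every set interpretable in $\Tt$ has a linear order definable over
  the same parameters.
\end{corollary}

\subsection{Definable types}
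Let $\Mm$ be a monster model of the theory of $\Tt$. Following a
strategy of Hrushovski \cite{hrushovski}, simplified by Johnson
\cite{johnson}, we deduce Theorem~\ref{main0} from two results on
definable types. One of them produces such types.

\begin{theorem}[{= Theorem~\ref{dense}}] \label{dense0}
  Let $A \subseteq \Mm^\eq$ be small. Every $A$-definable downward
  directed family of non-empty subsets of $\Mm^n$ is contained in an
  $A$-definable global type.
\end{theorem}

Here $A$ need not be algebraically closed. As consequences,
$\acl^\eq = \dcl^\eq$, and forking agrees with dividing over every set
(Corollaries~\ref{acl} and \ref{fork}). Density of definable types in
other differential fields was proved by Rideau \cite{rideau} and by
Brouette, Cubides Kovacsics, and Point \cite{BCP}. The other result
computes the codes.

\begin{theorem}[{= Theorem~\ref{tp-code}}] \label{code0}
  The code of a definable global $n$-type is interdefinable with a
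  sequence of codes of definable $\Oo$-submodules of powers of $\Mm$.
\end{theorem}

The method for Theorem~\ref{code0} is that of And\'ujar Guerrero and
Johnson \cite{AGJ}, who showed that definable types in $p$-adically
closed fields have real codes. They discard the extra predicates
needed for quantifier elimination, because a type in the smaller
language has at most $2^{\aleph_0}$ completions. They regard what
remains as a sequence of finite-dimensional valued vector spaces of
polynomials, and they analyze these spaces using the standard parts
that definability provides. We carry out the same three steps for
differential polynomials. The last step has a different outcome, as
the valued vector spaces need not split (Section~\ref{compare}).

\subsection{Outline}
In Section~\ref{tools} we recall quantifier elimination and count
completions. In Section~\ref{directed} we prove
Theorem~\ref{dense0}, and in Section~\ref{analysis} we prove
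Theorem~\ref{code0}. Section~\ref{app} combines them to give
Theorem~\ref{main0}. Section~\ref{necessity} proves
Theorem~\ref{sharp0} and is independent of
Sections~\ref{directed}--\ref{app}.

\subsection{Notation}
Let $T$ be the complete theory of $\Tt$ as an ordered differential
field. In a model of $T$, we write $C$ for the field of constants,
$\Oo$ for the convex hull of $C$, and $\mm$ for the maximal ideal of
$\Oo$. For $f \ne 0$ we put $f^\dagger = f'/f$. If $f > C$ then $f' >
0$; hence $f^\dagger > 0$ whenever $f \notin \Oo$. We write $K\{Y\}$
for the ring of differential polynomials over $K$ in a finite tuple
$Y$ of indeterminates, and $K\langle a \rangle$ for the differential
field generated by $a$ over $K$.

``Definable'' allows parameters, and ``$0$-definable'' does not. The
monster model $\Mm$ is chosen so that sets of size $2^{\aleph_0}$ are
small. A global type is a complete type over $\Mm$, viewed as a
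collection of definable sets. The code of a definable set $D$ is
$\code{D} \in \Mm^\eq$. The code $\code{p}$ of a definable global type
$p$ is the tuple of codes of the sets $\{b : \varphi(y,b) \in p\}$.
Two tuples are interdefinable if each lies in $\dcl^\eq$ of the other.

\section{Tools} \label{tools}

\subsection{Quantifier elimination}
In a model of $T$, consider the $0$-definable sets
\[
  \Lambda = \{-(y^\dagger)^\dagger : y \notin \Oo\}, \qquad
  \Omega = \{f : 4y'' + fy = 0 \text{ for some } y \ne 0\}.
\]

\begin{fact}[{\cite{ADH}}] \label{qe}
  The following hold.
  \begin{enumerate}
  \item \label{qe1} $T$ has quantifier elimination in the language of
    ordered differential rings expanded by the relation $f \in g\Oo$,
    multiplicative inversion (with $0^{-1} = 0$), and predicates for
    $\Lambda$ and $\Omega$.
  \item \label{qe2} The sets $\Lambda$ and $\Omega$ are downward
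    closed.
  \item \label{qe3} Let $F$ be an ordered valued differential field.
    As $i$ ranges over the embeddings of $F$ into models of $T$, the
    pair $(i^{-1}(\Lambda), i^{-1}(\Omega))$ takes at most two values.
  \end{enumerate}
\end{fact}
Part (\ref{qe1}) is \cite[Theorem~16.0.1]{ADH}. For (\ref{qe2}), see
\cite[Sections~11.8 and 14.2]{ADH}. Part (\ref{qe3}) says that a
pre-$H$-field has at most two $\Lambda\Omega$-cuts
\cite[Section~16.3]{ADH}.

Let $\Sigma_1$ be the downward closure of $C$, let $\Sigma_2 =
\Lambda$, and let $\Sigma_3 = \Omega$. For differential polynomials
$P$ and $Q$, put
\[
  D_i(P,Q) = \{y : Q(y) \ne 0 \text{ and } P(y)/Q(y) \in \Sigma_i\}.
\]

\begin{lemma} \label{normal}
  If $K \models T$, then every definable subset of $K^n$ is a Boolean
  combination of sets $\{y : P(y) > 0\}$ and $D_i(P,Q)$, with $P, Q
  \in K\{Y\}$ and $1 \le i \le 3$.
\end{lemma}
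\begin{proof}
  By induction on terms, each term with parameters in the language of
  Fact~\ref{qe}(\ref{qe1}) is piecewise a quotient $P(y)/Q(y)$. There
  are finitely many pieces, each defined by differential polynomial
  equations and inequations. Moreover, $f \in g\Oo$ holds if and only
  if either $f = g = 0$, or $g \ne 0$ and both $f/g$ and $-f/g$ lie in
  $\Sigma_1$. So atomic formulas have the required form, and
  quantifier elimination applies.
\end{proof}

\begin{remark} \label{complete}
  In any model of $T$, a non-empty definable subset of $C$ with an
  upper bound in $C$ has a supremum in $C$. Indeed, this is a
  first-order schema, and it holds in $\Tt$ because $C = \Rr$ there.
\end{remark}

\subsection{Completions of sign types}
Let $K \models T$, and let $a$ be a finite tuple in an elementary
extension. The \emph{sign type} of $a$ over $K$ is the function $P
\mapsto \sign P(a)$ on $K\{Y\}$. It depends only on $\tp(a/K)$. The
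next result is the analogue of the bound in \cite[Section~2.2]{AGJ}.

\begin{proposition} \label{count}
  At most $2^{\aleph_0}$ complete $n$-types over $K$ have a given sign
  type.
\end{proposition}
\begin{proof}
  The sign type determines the ordered differential field $F =
  K\langle a \rangle$, with $a$ named, up to isomorphism over $K$. By
  Fact~\ref{qe}(\ref{qe1}), $\tp(a/K)$ is then determined by the
  traces of $\Oo$, $\Lambda$, and $\Omega$ on $F$. By
  Fact~\ref{qe}(\ref{qe3}), it is enough to count the possible traces
  of $\Oo$. Each is a convex subring $R \subseteq F$ with $R \cap K =
  \Oo(K)$.

  Let $w$ be the valuation on $F$ whose ring is the convex hull of
  $\Oo(K)$. Each $R$ as above contains this ring, and so is determined
  by the convex subgroup $\Delta_R = w(R^\times)$ of $w(F^\times)$.
  Since $R \cap K = \Oo(K)$, we have $\Delta_R \cap w(K^\times) = 0$.
  The groups $\Delta_R$ form a chain, so their union $\Delta$ is a
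  group which embeds into $w(F^\times)/w(K^\times)$. This quotient has
  countable rational rank by Abhyankar's inequality, as $F/K$ has
  countable transcendence degree. Being torsion-free, $\Delta$ is
  countable. It therefore has at most $2^{\aleph_0}$ subgroups.
\end{proof}

\section{Directed families and definable types in $\Tt$} \label{directed}

Fix $n$ and a small set $A \subseteq \Mm^\eq$. A \emph{filter base} is
a non-empty family $\Ff$ of non-empty subsets of $\Mm^n$ such that the
intersection of any two members contains a member. It is
\emph{$A$-definable} if its members are the fibers of an $A$-definable
relation over an $A$-definable index set.

We will build a definable type by enlarging a filter base countably
many times. For other passages from definable filter bases to
definable types, see \cite{hrushovski,HL} and \cite[Section~5]{AGJ}.

\begin{definition}
  A filter base $\Ff$ \emph{decides} a set $D$ if some member of $\Ff$
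  is contained in $D$ or disjoint from $D$. A family $\Dd$ is a
  \emph{chain modulo $\Ff$} if for all $D, D' \in \Dd$ there is $F \in
  \Ff$ with $F \cap D \subseteq D'$ or $F \cap D' \subseteq D$.
\end{definition}

The sets decided by $\Ff$ form a Boolean algebra, and they remain
decided by any larger filter base.

\begin{lemma} \label{chain}
  Let $\Ff$ be an $A$-definable filter base, and let $\Dd$ be an
  $A$-definable family which is a chain modulo $\Ff$. Then some
  $A$-definable filter base $\Gg \supseteq \Ff$ decides every member
  of $\Dd$.
\end{lemma}
\begin{proof}
  Let $\Dd^+$ consist of the members of $\Dd$ that meet every member
  of $\Ff$. Then
  \[ \Gg = \Ff \cup \{F \cap D : F \in \Ff,\ D \in \Dd^+\} \]
  is an $A$-definable family of non-empty sets. Given $F_1, F_2 \in
  \Ff$ and $D_1, D_2 \in \Dd^+$, there is $F \in \Ff$ with $F
  \subseteq F_1 \cap F_2$ and, say, $F \cap D_1 \subseteq D_2$. Then
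  $F \cap D_1$ is contained in both $F_1 \cap D_1$ and $F_2 \cap D_2$.
  The other cases of directedness are immediate. Finally, each $D \in
  \Dd^+$ contains a member of $\Gg$, and each $D \in \Dd \setminus
  \Dd^+$ is disjoint from a member of $\Ff$.
\end{proof}

Enumerate the monomials in the variables $Y_i^{(k)}$, for $1 \le i \le
n$ and $k \ge 0$, as $m_1, m_2, \ldots$, including the monomial $1$.
Let $V_d \subseteq \Mm\{Y\}$ be the $\Mm$-linear span of $m_1, \ldots,
m_d$, with $V_0 = 0$. We identify $V_d$ with $\Mm^d$ by taking
coefficients. The evaluation map $V_d \times \Mm^n \to \Mm$ is then
$0$-definable.

\begin{theorem} \label{dense}
  Every $A$-definable filter base is contained in an $A$-definable
  global type. In particular, every non-empty $A$-definable subset of
  $\Mm^n$ belongs to an $A$-definable global type.
\end{theorem}
\begin{proof}
  Say that a filter base \emph{fixes the sign} of $P$ if $\sign P(y)$
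  is constant on one of its members.

  \begin{claim} \label{signs}
    For each $d$, every $A$-definable filter base $\Ff$ is contained
    in an $A$-definable filter base which fixes the sign of every $P
    \in V_d$.
  \end{claim}
  \begin{proof}
    The case $d = 0$ is trivial. By induction, assume that $\Ff$ fixes
    the signs of the elements of $V_{d-1}$. Let $\Dd$ consist of the
    sets
    \[
      \{y : m_d(y) > P(y)\} \quad \text{and} \quad
      \{y : m_d(y) \ge P(y)\}, \qquad P \in V_{d-1}.
    \]
    Given $P, Q \in V_{d-1}$, take $F \in \Ff$ on which $P - Q$ has
    constant sign. The traces on $F$ of the four sets attached to $P$
    and $Q$ are linearly ordered by inclusion. So $\Dd$ is a chain
    modulo $\Ff$. The filter base given by Lemma~\ref{chain} fixes the
    sign of $m_d - P$ for all $P \in V_{d-1}$. Every element of $V_d
    \setminus V_{d-1}$ is a scalar multiple of such a difference.
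  \end{proof}

  \begin{claim} \label{cuts}
    For each $d$ and $i$, every $A$-definable filter base $\Ff$ is
    contained in an $A$-definable filter base which decides $D_i(P,Q)$
    for all $P, Q \in V_d$.
  \end{claim}
  \begin{proof}
    Take $d' \ge d$ such that $V_{d'}$ contains all products of two
    elements of $V_d$. By Claim~\ref{signs}, we may assume that $\Ff$
    fixes the signs of the elements of $V_{d'}$. Given $P_1, Q_1, P_2,
    Q_2 \in V_d$, take $F \in \Ff$ on which $Q_1$, $Q_2$, and $P_1Q_2
    - P_2Q_1$ have constant signs. If $Q_j$ vanishes on $F$, then $F
    \cap D_i(P_j,Q_j)$ is empty. Otherwise we have, say, $P_1/Q_1 \le
    P_2/Q_2$ throughout $F$. As $\Sigma_i$ is downward closed,
    \[ F \cap D_i(P_2,Q_2) \subseteq D_i(P_1,Q_1). \]
    Thus $\{D_i(P,Q) : P, Q \in V_d\}$ is a chain modulo $\Ff$, and
    Lemma~\ref{chain} applies.
  \end{proof}

  Let $\Ff_0$ be the given filter base. By the claims, there are
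  $A$-definable filter bases $\Ff_0 \subseteq \Ff_1 \subseteq \cdots$
  such that, for $d \ge 1$, the family $\Ff_d$ decides $\{y : P(y) >
  0\}$ and $D_i(P,Q)$ for all $P, Q \in V_d$ and $i \le 3$. By
  Lemma~\ref{normal}, the filter base $\bigcup_d \Ff_d$ decides every
  definable set. So it generates a global type $p$.

  For each formula $\varphi(y,z)$, we have
  \[
    \{b : \varphi(y,b) \in p\} = \bigcup_{d < \omega}
    \{b : F \subseteq \varphi(\Mm,b) \text{ for some } F \in \Ff_d\}.
  \]
  This is a countable union of $A$-definable sets. So is its
  complement, by the same equation for $\neg\varphi$. By saturation,
  it is $A$-definable.
\end{proof}

\begin{corollary} \label{acl}
  For every small $A \subseteq \Mm^\eq$, we have $\acl^\eq(A) =
  \dcl^\eq(A)$.
\end{corollary}
\begin{proof}
  Let $e \in \acl^\eq(A)$, and let $Z$ be its finite orbit under
  $\Aut(\Mm/A)$. Take a $0$-definable map $\pi$ from some $\Mm^n$ onto
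  the sort of $e$. There is an $A$-definable global type containing
  $\pi^{-1}(Z)$. It contains $\pi^{-1}(e')$ for exactly one $e' \in
  Z$. Then $\Aut(\Mm/A)$ fixes $e'$, so $Z = \{e\}$.
\end{proof}

\begin{corollary} \label{fork}
  Every type over a small set $A \subseteq \Mm^\eq$ has an
  $A$-invariant global extension. A formula forks over $A$ if and only
  if it divides over $A$.
\end{corollary}
\begin{proof}
  By taking pushforwards, it is enough to treat a type $q$ in the
  field sort. The $A$-invariant global types form a closed set, which
  meets each formula of $q$ by Theorem~\ref{dense}. Compactness gives
  the extension. So no type over $A$ forks over $A$. In an NIP theory,
  forking equals dividing over sets with this property \cite{CK}, and
  $T$ is NIP by \cite[Section~16.6]{ADH}.
\end{proof}

\section{Codes of definable types in $\Tt$} \label{analysis}

\subsection{Half-spaces}
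\begin{definition}
  A \emph{half-space} in $V = \Mm^d$ is a set $H \subseteq V$, closed
  under addition and under multiplication by non-negative elements of
  $\Mm$, such that $H \cup -H = V$.
\end{definition}

Fix a definable half-space $H$. Then $N = H \cap -H$ is a subspace,
and $H$ makes $V/N$ an ordered $\Mm$-vector space. Signs,
inequalities, and absolute values of vectors will refer to their
images in $V/N$. Define
\[
  v \preccurlyeq w \iff |v| \le c|w| \text{ for some positive } c \in C.
\]
This is a definable total preorder on $V$, invariant under
multiplication by $\Mm^\times$. Let $\prec$ and $\asymp$ be the
associated strict order and equivalence relation. If $v \prec w$, then
$w + v \asymp w$, and $w + v$ has the same sign as $w$. The preorder
makes $V/N$ a valued vector space in the sense of
\cite[Section~2.3]{AGJ}.

The \emph{ball} of $w$ is $B(w) = \{v \in V : v \preccurlyeq w\}$. It
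is a definable $\Oo$-submodule of $V$. We have $B(aw) = aB(w)$ for $a
\in \Mm^\times$, and $B(w) = N$ for $w \in N$.

\begin{lemma}[Standard parts] \label{st}
  If $v \preccurlyeq w$ and $w \notin N$, then $v - cw \prec w$ for
  some $c \in C$.
\end{lemma}
\begin{proof}
  We may assume $w > 0$. The set $\{b \in C : bw \le v\}$ is
  definable, non-empty, and bounded above in $C$. By
  Remark~\ref{complete}, it has a supremum $c \in C$. Then $|v - cw|
  \le \varepsilon w$ for every positive $\varepsilon \in C$, so $v -
  cw \prec w$.
\end{proof}

Let $e_1, \ldots, e_d$ be the standard basis of $V$, and let $W_j$ be
the span of $e_1, \ldots, e_j$. Let $J$ be the set of $j$ such that
$e_j + W_{j-1}$ has a $\preccurlyeq$-least element, and this element
is not in $N$. For $j \in J$, choose such an element $u_j$ and put
$B_j = B(u_j)$. The ball $B_j$ does not depend on the choice of $u_j$,
so it is definable over $\code{H}$.

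\begin{lemma} \label{pivot}
  For each $w \in V \setminus N$, there are $j \in J$ and $a \in
  \Mm^\times$ with $w \asymp au_j$.
\end{lemma}
\begin{proof}
  Take $j$ minimal such that $W_j$ contains a vector $w' \asymp w$. As
  $w \notin N$, we have $j \ge 1$. By minimality $w' \notin W_{j-1}$,
  so $w' = au$ with $a \in \Mm^\times$ and $u \in e_j + W_{j-1}$.
  Suppose that some $u' \in e_j + W_{j-1}$ satisfies $u' \prec u$.
  Then $a(u - u') \asymp w$ and $a(u - u') \in W_{j-1}$, contradicting
  minimality. Hence $j \in J$ and $u \asymp u_j$.
\end{proof}

\begin{proposition} \label{module}
  The code of $H$ is interdefinable with the code of the definable
  $\Oo$-submodule
  \[ M = N \oplus \bigoplus_{j \in J} B_j \subseteq \Mm^{d(1 + |J|)}. \]
\end{proposition}
\begin{proof}
  We have seen that $M$ is definable over $\code{H}$. Conversely, let
  $\sigma \in \Aut(\Mm)$ fix $\code{M}$, and let $H' = \sigma(H)$.
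  Applying the constructions above to $H'$ gives the same set of
  indices $J$, the subspace $\sigma(N) = N$, and the balls
  $\sigma(B_j) = B_j$. By Lemma~\ref{pivot}, the collection of all
  balls is
  \[ \{N\} \cup \{aB_j : j \in J,\ a \in \Mm^\times\} \]
  for both $H$ and $H'$. Now $v \preccurlyeq w$ holds exactly when
  every ball containing $w$ contains $v$. So $H$ and $H'$ induce the
  same preorder $\preccurlyeq$.

  Let $w \notin N$. By Lemmas~\ref{pivot} and \ref{st}, there are $j
  \in J$, $a \in \Mm^\times$, and $c \in C$, chosen independently of
  $\sigma$, with
  \[ w \asymp au_j \quad \text{and} \quad w - cau_j \prec au_j. \]
  Necessarily $c \ne 0$. Hence $w$ and $cau_j$ have the same sign with
  respect to $H'$. It follows that $H'$ is determined by the signs it
  gives to the vectors $u_j$. So $H$ has at most $2^d$ conjugates over
  $\code{M}$. By Corollary~\ref{acl}, $\code{H} \in
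  \dcl^\eq(\code{M})$.
\end{proof}

\subsection{From half-spaces to types}
Let $p$ be a definable global $n$-type. With $V_d$ as in
Section~\ref{directed}, put
\[ H_d(p) = \{P \in V_d : p \vdash P(y) \ge 0\}. \]
This is a definable half-space in $V_d = \Mm^d$, and $H_d(p) =
H_{d+1}(p) \cap V_d$.

\begin{theorem} \label{tp-code}
  The code $\code{p}$ is interdefinable with $(\code{H_d(p)} : d <
  \omega)$, and hence with a sequence of codes of definable
  $\Oo$-submodules of powers of $\Mm$.
\end{theorem}
\begin{proof}
  Let $B = \{\code{H_d(p)} : d < \omega\}$. Clearly $B \subseteq
  \dcl^\eq(\code{p})$. All conjugates of $p$ under $\Aut(\Mm/B)$ have
  the same sign type over $\Mm$. By Proposition~\ref{count}, there are
  at most $2^{\aleph_0}$ of them. Each coordinate of $\code{p}$ thus
  has a small orbit over $B$, and so lies in $\acl^\eq(B)$. This
  equals $\dcl^\eq(B)$ by Corollary~\ref{acl}. The last assertion
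  follows from Proposition~\ref{module}.
\end{proof}

\subsection{Comparison with $p$-adically closed fields} \label{compare}
In \cite{AGJ}, the valued vector spaces attached to a definable type
are split. A space of dimension $d$ has $d$ orbits of values, and its
valuation is determined by a complete flag. This is why the codes
there are real.

In $\Tt$, Lemma~\ref{st} lets us improve an approximation, but there
may be no best approximation. Let $\ell_0 = x$, $\ell_{k+1} = \log
\ell_k$, and
\[
  \lambda_k = \frac{1}{\ell_0} + \frac{1}{\ell_0\ell_1} + \cdots +
  \frac{1}{\ell_0 \cdots \ell_k}.
\]
This sequence is cofinal in $\Lambda(\Tt)$, and it is pseudo-Cauchy
with no pseudolimit in $\Tt$ \cite[Chapter~11]{ADH}. If $\lambda$ is a
pseudolimit in an elementary extension, then $\{(a,b) \in \Tt^2 : a +
b\lambda \ge 0\}$ is a half-space, definable using $\Lambda$. Here $N
= 0$ and $J = \{1\}$, so a two-dimensional space has only one orbit of
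values. For this reason Proposition~\ref{module} uses balls in place
of a flag.

\section{Application to imaginaries} \label{app}

\begin{theorem} \label{ei}
  Every $e \in \Mm^\eq$ is interdefinable with the code of a definable
  half-space, and with the code of a definable $\Oo$-submodule of a
  power of $\Mm$.
\end{theorem}
\begin{proof}
  Take a $0$-definable map $\pi$ from some $\Mm^n$ onto the sort of
  $e$. By Theorem~\ref{dense}, there is an $e$-definable global type
  $p$ containing $\pi^{-1}(e)$. As $p$ contains no other fiber of
  $\pi$, every automorphism fixing $p$ fixes $e$. So $e$ and
  $\code{p}$ are interdefinable. By Theorem~\ref{tp-code}, $e$ is
  definable over finitely many of the codes $\code{H_d(p)}$. The one
  with the largest index determines the others, and is therefore
  interdefinable with $e$. Now apply Proposition~\ref{module}.
\end{proof}

\begin{theorem} \label{uniform}
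  Let $K \models T$, and let $E$ be a definable equivalence relation
  on a definable set $X \subseteq K^n$. Then there is a family
  $\{M_a\}_{a \in X}$ of $\Oo$-submodules of some $K^N$, definable
  over the same parameters as $E$, such that $a \mathrel{E} b$ if and
  only if $M_a = M_b$.
\end{theorem}
\begin{proof}
  First suppose that $E$ is $0$-definable. We may assume $K = \Mm$.
  Let $e \in X/E$. By Theorem~\ref{ei}, there is an $e$-definable
  module whose code is sent to $e$ by a $0$-definable function. This
  is a first-order property of $e$. So $e$ lies in a $0$-definable set
  $Z \subseteq X/E$ which indexes a $0$-definable family of pairwise
  distinct submodules of some $\Mm^d$.

  By compactness, $X/E$ is partitioned into finitely many such sets
  $Z_1, \ldots, Z_r$, with families $\{M_{i,e}\}_{e \in Z_i}$ in
  $\Mm^{d_i}$. If the class $e$ of $a$ lies in $Z_i$, let $M_a$ be the
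  submodule of $\bigoplus_{k=1}^r (\Mm \oplus \Mm^{d_k})$ which is
  $\Mm \oplus M_{i,e}$ in the $i$th summand and zero in the others.
  Then $M_a$ determines both $i$ and $e$, as required.

  In general, write $E = E_c$ and $X = X_c$ for a tuple of parameters
  $c$. Consider the pairs $(a,z)$ such that $E_z$ is an equivalence
  relation on $X_z$ and $a \in X_z$. Declare $(a,z)$ and $(b,z')$
  equivalent if $z = z'$ and $a \mathrel{E_z} b$. Apply the first case
  to this $0$-definable relation, and set $z = c$.
\end{proof}

\begin{corollary} \label{order}
  Every sort of $T^\eq$ has a $0$-definable linear order.
\end{corollary}
\begin{proof}
  By Theorem~\ref{ei} and the compactness argument above, the sort has
  a finite $0$-definable partition in which each piece indexes a
  $0$-definable family of pairwise distinct half-spaces in some
  $\Mm^d$. So it is enough to order half-spaces uniformly.

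  Let $H \ne H'$ have sign functions $s, s' : \Mm^d \to \{-1,0,1\}$.
  Take $j$ minimal such that $s$ and $s'$ differ on $W_j$. Then the
  functions $v \mapsto s(e_j - v)$ and $v \mapsto s'(e_j - v)$ on
  $W_{j-1}$ are distinct. We claim that they are pointwise comparable.
  Otherwise there are $v, w \in W_{j-1}$ with
  \[ s(e_j - v) > s'(e_j - v), \qquad s(e_j - w) < s'(e_j - w). \]
  Then $s(e_j - v) \ge 0 \ge s(e_j - w)$, so $s(w - v) \ge 0$.
  Similarly $s'(w - v) \le 0$. Since $s$ and $s'$ agree on $W_{j-1}$,
  both vanish at $w - v$. But then each takes the same value at $e_j -
  v$ as at $e_j - w$, a contradiction.

  Put $H < H'$ if $s(e_j - v) \le s'(e_j - v)$ for all $v \in
  W_{j-1}$. This lexicographic rule gives a linear order, and it is
  first-order in $H$ and $H'$.
\end{proof}

\section{The necessity of new sorts} \label{necessity}

A \emph{lattice} in $K^n$ is a free $\Oo$-submodule of rank $n$. The
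\emph{geometric sorts} are the field $K$, the sets $\mathsf{S}_n$ of
lattices in $K^n$, and the sets $\mathsf{T}_n = \bigsqcup_{M \in
\mathsf{S}_n} M/\mm M$. Consider the $0$-definable set
\[ I = \Oo \cup \{f \ne 0 : f^\dagger \in \mm\}. \]

\begin{lemma} \label{flat}
  Let $K \models T$ have constant field $\Rr$, and let $t > \Rr$
  satisfy $t' = t$. Then
  \[ I = \{f \in K : |f| < t^{1/n} \text{ for all } n \ge 1\}. \]
  In particular, $I$ is a proper convex subring.
\end{lemma}
\begin{proof}
  Both sides contain $\Oo$, so consider $f \notin \Oo$. Then
  $f^\dagger > 0$. If $|f|^n < t$ for all $n$, then $t/f^n \notin \Oo$
  for all $n$. Hence $1 - nf^\dagger > 0$ for all $n$, and $f^\dagger
  \in \mm$. If instead $|f|^n \ge t$ for some $n$, then $f^{n+1}/t
  \notin \Oo$. Hence $(n+1)f^\dagger > 1$, and $f^\dagger \notin \mm$.
\end{proof}

In $\Tt$ we can take $t = e^x$, so such a $t$ exists in every model
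with constant field $\Rr$. The lemma shows that the order topology on
$K/I$ is first countable. We will work in a model where $K$, $K/\Oo$,
and the value group are far from first countable.

\subsection{Definable sets of surreal numbers}
\begin{fact} \label{large}
  The following hold.
  \begin{enumerate}
  \item \label{l1} For each uncountable cardinal $\kappa$, the surreal
    numbers of length less than $\kappa$, with the
    Berarducci--Mantova derivation, form a model $\No(\kappa)$ of $T$
    with constant field $\Rr$ \textup{\cite{surreal}}.
  \item \label{l2} Let $L \models T$ and let $P$ be a differential
    polynomial over $L$ in one variable. If $P(a)P(b) < 0$, then $P$
    has a zero in $L$ between $a$ and $b$ \textup{\cite{divp}}.
  \item \label{l3} If $L_0$ is an elementary submodel of $L \models T$
    with the same constants, then every element of $L$ which is
    differentially algebraic over $L_0$ lies in $L_0$
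    \textup{\cite[Theorem~16.0.3]{ADH}}.
  \end{enumerate}
\end{fact}

Put $\mu = 2^{|\Rr|}$ and $\kappa = \mu^{++}$. For the rest of the
section, let $K = \No(\kappa)$ and $L = \No(\kappa^+)$, and fix $t \in
K$ as in Lemma~\ref{flat}. We use two standard properties of surreal
numbers \cite{gonshor}. If $U < U'$ are subsets of $K$ of size at most
$\mu^+$, then some element of $K$ lies strictly between them. Also,
every cut in $K$ is realized in $L$.

The bound on zero sets in the next proof comes from \cite{dimension}.

\begin{lemma} \label{convex}
  Every definable set $D \subseteq K$ is a union of at most $\mu$
  convex sets.
\end{lemma}
\begin{proof}
  Choose $s_i \in L$ with $\Sigma_i(K) < s_i < K \setminus
  \Sigma_i(K)$. For $y \in K$ and $P, Q \in K\{Y\}$,
  \[ y \in D_i(P,Q) \iff s_iQ(y)^2 - P(y)Q(y) > 0. \]
  By Lemma~\ref{normal}, there are non-zero $R_1, \ldots, R_k \in
  L\{Y\}$ whose signs at $y \in K$ determine whether $y \in D$. Let $Z
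  \subseteq L$ be the union of their zero sets. Take an elementary
  submodel $L_0$ of $L$ of size $|\Rr|$, containing $\Rr$ and the
  coefficients of the $R_j$. By Fact~\ref{large}(\ref{l3}), $Z
  \subseteq L_0$.

  Partition $K$ according to the function $z \mapsto \sign(y - z)$ on
  $Z$. There are at most $\mu$ classes, and each is convex. By
  Fact~\ref{large}(\ref{l2}), each $R_j$ has constant sign on each
  class. So $D$ is a union of classes.
\end{proof}

\subsection{Maps into the geometric sorts}
Consider the four divisible ordered abelian groups
\[ K/I, \qquad K, \qquad K/\Oo, \qquad
   \Gamma = K^{>0}/(\Oo^\times \cap K^{>0}). \]
We write all four additively, and by an \emph{interval} we mean a
non-empty open interval. Each group is a quotient of $K$ or $K^{>0}$
with convex classes. So Lemma~\ref{convex} gives the following for
each of them:
\begin{equation}
  \text{A definable subset with more than $\mu$ elements contains an
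  interval.} \tag{$\ast$}
\end{equation}

\begin{lemma} \label{sizes}
  The following hold.
  \begin{enumerate}
  \item \label{s1} In $K$, $K/\Oo$, and $\Gamma$, every set of at most
    $\mu^+$ positive elements has a positive strict lower bound.
  \item \label{s2} In $K/I$, the classes of the elements $t^{1/n}$ are
    positive and tend to $0$.
  \item \label{s3} In all four groups, every interval has more than
    $\mu$ elements.
  \end{enumerate}
\end{lemma}
\begin{proof}
  For (\ref{s1}), let the given elements have representatives
  $f_\alpha \in K$. In the three cases, choose $g \in K$ satisfying $0
  < g < f_\alpha$, or $\Rr < g < f_\alpha/2$, or $\Rr < g <
  \sqrt{f_\alpha}$, respectively, for all $\alpha$. Part (\ref{s2})
  follows from Lemma~\ref{flat}.

  For $K$, $K/\Oo$, and $\Gamma$, part (\ref{s3}) follows from
  (\ref{s1}), since an interval $(0,\varepsilon)$ has no positive
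  lower bound. For $K/I$, recursively choose $b_\alpha \in K$ for
  $\alpha < \mu^+$ such that $b_\alpha > 1$, $b_\alpha > 2b_\beta$ for
  all $\beta < \alpha$, and $b_\alpha < t^{1/k}$ for all $k \ge 1$.
  This is possible because each $2b_\beta$ lies in $I$. For $\beta <
  \alpha$,
  \[
    \frac{t^{1/n}}{b_\beta} - \frac{t^{1/n}}{b_\alpha} >
    \frac{t^{1/n}}{2b_\beta} > t^{1/(2n)}.
  \]
  So the image of $[0,t^{1/n}]$ in $K/I$ has more than $\mu$ elements.
  By (\ref{s2}), every interval in $K/I$ contains a translate of such
  an image.
\end{proof}

\begin{proposition} \label{constant}
  Let $U \subseteq K/I$ be an interval, and let $G$ be $K$, $K/\Oo$,
  or $\Gamma$. Then every definable map $f : U \to G$ is constant on
  some subinterval.
\end{proposition}
\begin{proof}
  Suppose not. By ($\ast$), every fiber of $f$ has at most $\mu$
  elements. For positive $\varepsilon \in G$, let $U_\varepsilon$ be
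  the definable set of $y \in U$ such that every interval around $y$
  contains some $z \in U$ with $|f(z) - f(y)| > \varepsilon$.

  Each $y \in U$ lies in some $U_\varepsilon$. Indeed, by
  Lemma~\ref{sizes}(\ref{s2}) there is a sequence $y_n \to y$ in $U$
  with $f(y_n) \ne f(y)$. By Lemma~\ref{sizes}(\ref{s1}), the elements
  $|f(y_n) - f(y)|$ have a positive strict lower bound.

  Now choose $\mu^+$ points of $U$. The sets $U_\varepsilon$ grow as
  $\varepsilon$ decreases, so by Lemma~\ref{sizes}(\ref{s1}) a single
  $U_\varepsilon$ contains all these points. By ($\ast$), it contains
  an interval $U'$. As $|U'| > \mu$ and the fibers of $f$ have size at
  most $\mu$, we have $|f(U')| > \mu$. So $f(U')$ contains an interval
  $W$, which we may take of length at most $\varepsilon$. Since $|W| >
  \mu$, the set $U' \cap f^{-1}(W)$ has more than $\mu$ elements, and
  so contains an interval $U''$. Any two values of $f$ on $U''$ differ
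  by at most $\varepsilon$. This contradicts $U'' \subseteq
  U_\varepsilon$.
\end{proof}

\begin{theorem} \label{sharp}
  There is no definable injection from $\Tt/I$ into a finite product
  of geometric sorts. Consequently, $T$ does not eliminate imaginaries
  in the geometric sorts.
\end{theorem}
\begin{proof}
  The existence of parameters for which a given formula defines such
  an injection is a first-order statement. So we may replace $\Tt$
  with $K$. It is enough to show that a definable map $f$ from an
  interval $U \subseteq K/I$ to a geometric sort is constant on a
  subinterval, since we can then treat the factors of a product one at
  a time. For the field sort, this is Proposition~\ref{constant}.

  For $\mathsf{S}_n$, use induction on $n$. The case $n = 1$ is
  Proposition~\ref{constant}, as $\mathsf{S}_1$ is in definable
  bijection with $\Gamma$. For $n > 1$, the intersection $f(y) \cap
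  (K^{n-1} \times 0)$ is a lattice in $K^{n-1}$, and the projection of
  $f(y)$ to the last coordinate is a lattice in $K$. After shrinking
  $U$, both are independent of $y$. After a fixed linear change of
  coordinates, they are $\Oo^{n-1}$ and $\Oo$. Then $f(y)$ is
  determined by the coset
  \[ \{u \in K^{n-1} : (u,1) \in f(y)\} \in (K/\Oo)^{n-1}. \]
  Applying Proposition~\ref{constant} to each coordinate makes this
  coset constant on a subinterval.

  For $\mathsf{T}_n$, first shrink $U$ so that the underlying lattice
  $M$ is constant. Then $f$ takes values in $M/\mm M \cong \Rr^n$.
  Since $|U| > \mu$, some fiber has more than $\mu$ elements, and it
  contains an interval by ($\ast$).
\end{proof}

\section{Open problems} \label{open}

Theorem~\ref{uniform} reduces the imaginaries of $\Tt$ to its
definable $\Oo$-submodules, and it would be useful to classify these.
Submodules of $\Tt$ itself correspond to definable cuts in the value
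group. In higher rank one must also account for examples like that of
Section~\ref{compare}. We do not know whether direct sums of rank one
modules, in arbitrary position, already code all imaginaries. Nor do
we know whether the integer $N$ in Theorem~\ref{uniform} can be
bounded independently of $E$.

One can also ask about the expansion of $\Tt$ by exponentiation. Our
proof uses the fact that the parameters of a formula enter only as
coefficients of differential polynomials, so it does not apply to that
expansion.

\end{document}
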